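\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bc}{\mathbb C}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bp}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title[The four-strand braid group is linear over $\bz$]
{Linearity of the four-strand braid group over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the braid group $B_4$, the group $\Aut(F_2)$ and the mapping class group of the five-punctured sphere are linear over $\bz$. The representation is a limit of discrete quantum representations in $PU(4,2)$, whose kernels we prove to be generated by powers of Dehn twists. We also obtain the Andersen--Masbaum--Ueno conjecture for the five-punctured sphere.
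\end{abstract}

\maketitle

\section{Introduction}

Krammer \cite{Kr1,Kr2} and Bigelow \cite{Bi} proved that the braid groups $B_n$ are linear, and the same follows for mapping class groups of punctured spheres \cite{BB}. Their representation depends on two parameters, and the proofs of faithfulness need one of these to be transcendental. This leaves the question whether $B_n$ is linear over $\bz$, or even over $\mathbb Q$. The answer is yes for $n=3$, since $B_3$ modulo its centre is $PSL(2,\bz)$. To our knowledge it has been open for every $n\ge4$. Scherich \cite{Sc} found discrete specializations at algebraic numbers, but did not show that they are faithful. For $n=4$ the question is equivalent to the same question for $\Aut(F_2)$, and for the mapping class group $\Gamma$ of the five-punctured sphere. Both groups contain $B_4/Z(B_4)$ with finite index \cite{DFG,Bir}.

Quantum representations \cite{BHMV} are defined over number fields, but they kill a power of each Dehn twist. There are two standard problems about them. The first asks whether these powers generate the kernel; see for instance \cite{FK,DS}. The second is the conjecture of Andersen, Masbaum and Ueno \cite{AMU} that a pseudo-Anosov class has infinite order at all large levels. The conjecture is known for the four-punctured sphere \cite{AMU}, for the once-punctured torus \cite{Sa}, and for special families of classes on other surfaces, such as those in \cite{EJ}. The kernel has been found when the image is a triangle group \cite{FK}, and in a few cases where it is a complex hyperbolic lattice. The case closest to ours is the quotient of $\Gamma$ by fifth powers of Dehn twists. It is a uniform lattice in $PU(2,1)$ \cite{Hi,DM}, and Deroin and March\'e \cite{DeM} recognized the lattice embedding as a quantum representation. For suitable large exponents the quotients are hyperbolic groups \cite{DHS}, but we know of no earlier proof that any of those is linear.

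Our construction starts from the setting of the local rigidity theorem of Kim and Zhang \cite{KZ}, which builds on \cite{GM,KKP,Kl}. They split a symmetric power $S^m(V)$ of the standard representation of $SU(n,1)$ under $U(n)$. Hodge theory confines a first order deformation of a uniform lattice, viewed as a one-form, to a single summand. An invariant form which is indefinite on the whole module is definite on that summand, and integrating this sign excludes the deformation. In our argument an analogous sign excludes a kernel. The one-form is now the differential of a period map, it takes values in the middle summand of a bundle modelled on $S^2(V)$, and the sign is integrated along paths. The representation $S^2(V)$ of the lattice above is locally rigid. We therefore vary the exponent, and with it the group, and modify the last summand of the bundle to compensate.

We first prove a general criterion and then apply it to $\Gamma$. Let $(W,h)$ be a Hermitian space of signature $(k,n)$. Let $Z$ be a connected complex manifold of dimension $n$, the number of negative squares of $h$. If $\Phi:Z\to\bp(W)$ is holomorphic and takes values in the positive lines, we regard $d\Phi$ as a $(1,0)$-form with values in $\Hom(\Phi,\Phi^\perp)$.

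\begin{thm}\label{general}
Let a discrete group $\Lambda$ act on $Z$ holomorphically, faithfully, properly and cocompactly, and let $\Phi$ be equivariant for a homomorphism $\rho:\Lambda\to PU(W)$. Suppose that
\begin{equation}\label{positivity}
-h\big(d\Phi(w)v,\,d\Phi(w)v\big)>0
\end{equation}
for all $z\in Z$, $0\ne w\in T_zZ$ and $0\ne v\in\Phi(z)$. Then $\rho$ is faithful, discrete and a quasi-isometric embedding. If $\gamma\in\Lambda$ has infinite order, a lift of $\rho(\gamma)$ to $U(W)$ has an eigenvalue off the unit circle.
\end{thm}

Let $\Gamma[p]$ be the subgroup of $\Gamma$ generated by the $p$-th powers of all Dehn twists, and put $\Gamma_p=\Gamma/\Gamma[p]$. Take a basis $y,x_j$ $(j\in\bz/5)$ of $\bc^6$. For $q\in\bc^*$ define matrices $S_j$ by
\begin{equation}\label{matrices}
\begin{split}
&S_jx_j=-q^{-1}x_j,\qquad S_jx_{j\pm2}=x_{j\pm2},\qquad S_jy=y-(1+q^{-1})x_j,\\
&S_jx_{j\pm1}=-q^2x_{j\pm1}-x_j-qx_{j\mp2}+qy .
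\end{split}
\end{equation}
Sending the standard half-twists $\sigma_j$ to the $S_j$ gives a homomorphism $\rho_q:\Gamma\to PGL(6,\bc)$. It is the quantum representation with all five punctures coloured by $2$; see \S2.

\begin{thm}\label{main}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $p\ge7$ be odd and $q_p=i\,e^{\pi i/2p}$. The kernel of $\rho_{q_p}$ is $\Gamma[p]$. Up to conjugation, $\rho_{q_p}$ embeds $\Gamma_p$ discretely and quasi-isometrically in $PU(4,2)$.
\item For $q=i$ the representation $\rho_i:\Gamma\to PGL(6,\bz[i])$ is faithful. Hence $\Gamma$, $B_4$ and $\Aut(F_2)$ embed in $GL(m,\bz)$ for some $m$.
\end{enumerate}
\end{thm}

\begin{thm}\label{amu}
If $\phi\in\Gamma$ is pseudo-Anosov, then $\rho_q(\phi)$ has infinite order for every root of unity $q$ of sufficiently large order.
\end{thm}

The order of $q_p$ is $p$ if $p\equiv3\pmod4$ and $2p$ otherwise, and Galois conjugation does not change the kernel. So (i) solves the kernel problem for the five-punctured sphere at infinitely many levels, among them all $SO(3)$ levels $p\ge7$ with $p\equiv3\pmod 4$. It also shows that Hirzebruch's coverings of the complete quadrilateral \cite{Hi} have linear fundamental groups for every odd exponent $p\ge7$. These surfaces are aspherical \cite{Pa} but are not locally symmetric.

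Theorem \ref{general} is a Hermitian relative of the fact that a complete spacelike submanifold of maximal dimension in pseudo-hyperbolic space is a graph; see \cite{CTT}. Its proof uses a gradient flow in the manner of Filip \cite{Fi}. Hodge structures on quantum representations are studied in \cite{DeM,Go}. We construct the one we need directly, by modifying the symmetric square of Simpson's uniformizing Higgs bundle \cite{Si}. The theorems of Krammer and Bigelow are not used.

\section{Preliminaries}

Place the five punctures in cyclic order on $\mathbb R\cup\{\infty\}$, at
\begin{equation}\label{config}
-1-u,\quad -1+u,\quad 1-v,\quad 1+v,\quad\infty,
\end{equation}
with $u=v>0$ small. Let $\sigma_j$, $j\in\bz/5$, be the half-twist along the arc from the $j$-th puncture to the next. Any four consecutive $\sigma_j$ generate $\Gamma$. With $\delta=\sigma_1\sigma_2\sigma_3\sigma_4$, the defining relations among $\sigma_1,\dots,\sigma_4$ are the braid relations together with $\delta^5=1$ and $\delta\sigma_4\sigma_3\sigma_2\sigma_1=1$ \cite{Bir}. We have $\delta\sigma_j\delta^{-1}=\sigma_{j+1}$ and
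\begin{equation}\label{twist}
(\sigma_3\sigma_4)^3=\sigma_1^2,
\end{equation}
since both sides are the Dehn twist about the curve enclosing the first two punctures. The map $z\mapsto-z$ gives an involution $\iota\in\Gamma$ with $\iota\sigma_j\iota=\sigma_{4-j}$. In particular $\sigma_1,\sigma_3,\sigma_4,\iota$ generate $\Gamma$.

The pure subgroup $\Gamma^0$ has quotient $\mathfrak S_5$ and is isomorphic to $F_3\rtimes F_2$. It is a direct factor of the pure braid group on four strands. So it is residually torsion-free nilpotent \cite{FR}, and hence residually a finite $3$-group.

The formulas (\ref{matrices}) are invariant under $j\mapsto j+1$ and $j\mapsto-j$. A short computation gives
$$
S_1S_3=S_3S_1,\qquad S_1S_2S_3S_4\,x_j=q^2x_{j+1},\qquad S_1S_2S_3S_4\,y=q^2y .
$$
These identities and the two symmetries imply the braid relations, and the other two relations up to scalars. Thus $\rho_q$ is well defined. For $q=A^4$ it is the projective action on the Kauffman bracket skein module of the ball with five boundary points of colour $2$, written in the basis of planar graphs \cite{Ya,FKr}. Here $y$ is the five-valent vertex, and $x_j$ is an arc from $j$ to $j+1$ together with a trivalent vertex. When $q$ has finite order at least $7$, this module is the space of conformal blocks \cite{BHMV}. For the relation between such modules and the Lawrence--Krammer representation see \cite{Zi}. Our proofs use only (\ref{matrices}).

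Let $\cT$ be Teichm\"uller space. The group $\Gamma^0$ acts freely on it with quotient $M_{0,5}$. The compactification $Y=\overline M_{0,5}$ is the del Pezzo surface with $K_Y^2=5$. Its boundary $D$ consists of ten $(-1)$-curves $D_{jk}$, along which the punctures $j$ and $k$ collide. Each meets three others, so $D$ has $15$ nodes, and the meridians are the Dehn twists. We have $D\sim-2K_Y$, and five of the curves forming a cycle add up to $-K_Y$.

From now on $p\ge7$ is odd. Let $\pi:X\to Y$ be the branched covering with group $H_1(M_{0,5},\bz/p)=(\bz/p)^5$. By \cite{Hi} the surface $X$ is smooth and $\pi^*D_{jk}=pR_{jk}$ with $R_{jk}$ smooth. Put $R=\sum R_{jk}$. Near a smooth point of $R$ there are coordinates with $R=\{t=0\}$ and $\pi(t,s)=(t^p,s)$. Near a node there are coordinates with $R=\{ts=0\}$ and $\pi(t,s)=(t^p,s^p)$. We call such coordinates adapted.

Let $H$ be the sum of the five $R_{jk}$ over a cycle. Then $pH\sim-\pi^*K_Y$, so $H$ is ample, and numerically
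\begin{equation}\label{numbers}
\begin{split}
&R\equiv2H,\qquad K_X\equiv(p-2)H,\qquad H^2=5p^3,\qquad R_{jk}^2=-p^3,\\
&c_2(X)=p^3(2p^2-10p+15).
\end{split}
\end{equation}
The last formula adds the Euler numbers $2$, $-1$ and $1$ of the strata of $Y$, each counted with the number of points above it.

Let $Z_p$ be the universal cover of $X$. The meridians of $R$ are the $p$-th powers of Dehn twists, so the complement of the preimage of $R$ in $Z_p$ is $\cT/\Gamma[p]$. The action of $\Gamma_p$ on this set extends to a proper cocompact action on $Z_p$. It is faithful, because $\Gamma^0/\Gamma[p]$ acts freely on $\cT/\Gamma[p]$ and $\mathfrak S_5$ acts faithfully on $Y$.

Finally, $u$ and $v$ in (\ref{config}) are complex coordinates on $Y$ at $D_{12}\cap D_{34}$. The half-twists $\sigma_1$ and $\sigma_3$ turn $u$ and $v$, respectively, through the angle $\pi$, and $\iota$ exchanges them. Write $u=t^p$, $v=s^p$ and $\xi=e^{\pi i/p}$. Then near a point $o\in Z_p$ over this node,
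\begin{equation}\label{local}
\sigma_1(t,s)=(\xi t,s),\qquad\sigma_3(t,s)=(t,\xi s),\qquad\iota(t,s)=(s,t).
\end{equation}
The opposite convention for half-twists would replace $\xi$ and $q_p$ by their complex conjugates, which affects none of the theorems.

\section{General faithfulness results}

\subsection{Higgs bundles and discrete groups}

We shall use the following two theorems.

\begin{thm}[Simpson {\cite[Theorem 1, Proposition 3.4 and \S8]{Si}}]\label{simpson}
Let $E=\bigoplus E^k$ be a holomorphic bundle on a polarized smooth projective surface, with a holomorphic map $\theta:E^k\to E^{k+1}\otimes\Omega^1$ such that $\theta\wedge\theta=0$. Assume that $c_1(E)$ and $\ch_2(E)$ vanish rationally, and that every $\theta$-invariant saturated subsheaf other than $0$ and $E$ has negative degree. Then $E$ has a Hermitian metric, unique up to a constant factor, for which $\nabla+\theta+\theta^*$ is flat, where $\nabla$ is the Chern connection. The $E^k$ are orthogonal, and the flat connection preserves the form $h$ which equals $(-1)^k$ times the metric on $E^k$.
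\end{thm}

\begin{thm}[Zassenhaus, Kazhdan--Margulis {\cite[Theorem 8.16]{Ra}}]\label{zass}
Every Lie group has a neighbourhood $U$ of the identity such that, for each discrete subgroup $\Lambda$, the set $\Lambda\cap U$ lies in a connected nilpotent Lie subgroup.
\end{thm}

For Theorem \ref{amu} we also need two forms of the Schwarz lemma. A period map is Lipschitz for the Kobayashi metric of its source, with a constant depending only on the period domain \cite{GS}. A holomorphic map from a complete K\"ahler manifold to the hyperbolic disc is Lipschitz, with a constant depending only on a lower bound for the Ricci curvature \cite{Yau}.

\subsection{Proof of Theorem \ref{general}}\label{retraction}

Let $\cS$ be the symmetric space of $PU(W)$, that is, the set of negative definite $n$-planes in $W$. For $z\in Z$ and a unit vector $v\in\Phi(z)$, put $P_z=d\Phi(T_zZ)v\subset\Phi(z)^\perp$. By (\ref{positivity}) we have $P_z\in\cS$, and $-h$ induces a $\Lambda$-invariant metric on $Z$. This metric is complete, since the action is cocompact. We shall construct a map
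\begin{equation}\label{kappa}
\kappa:\cS\to Z\quad\text{which is equivariant and $1$-Lipschitz, with }\kappa(P_z)=z.
\end{equation}

Fix $P\in\cS$. Write a unit vector of $\Phi(z)$ as $v=a+b$ with $a\in P^\perp$ and $b\in P$. We measure lengths by $h$ on $P^\perp$ and by $-h$ on $P$. Define $r=r_P(z)\ge0$ by
$$
|a|=\cosh r,\qquad|b|=\sinh r .
$$
The projection $P_z\to P$ is an isomorphism, because $P_z$ is negative, $P^\perp$ is positive and the dimensions agree. At a zero of $r$, the $P$-component of a local holomorphic lift of $\Phi$ therefore has invertible differential. So the zeros of $r$ are isolated.

Suppose that $r(z)>0$. Take the vector $v'=a'+b\in P_z$ which projects to $b$. It corresponds to a tangent vector $w$ at $z$, and it is the velocity of a lift of $\Phi$ by unit vectors in the direction $w$. From $h(v',v)=0$ we get $h(a',a)=|b|^2$, so $|a'|\ge|b|^2/|a|$. Hence
$$
\|w\|^2=|b|^2-|a'|^2\le|b|^2-\frac{|b|^4}{|a|^2}=\tanh^2r .
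$$
The derivative of $|b|$ along $w$ is $|b|$, so $dr(w)=\tanh r$. Thus
$$
|\nabla r|\ge1\quad\text{wherever }r>0 .
$$

Follow the vector field $-\nabla r/|\nabla r|^2$ from $z$. Its speed is at most $1$, and it decreases $r$ at unit rate. By completeness the trajectory exists on $[0,r(z))$ and converges to a zero of $r$, at distance at most $r(z)$ from $z$.

Let $z_0$ be a zero and $B$ a small closed ball around it containing no other zero. For $0<\epsilon<\min_{\partial B}r$ the set $B\cap\{r<\epsilon\}$ is open, and no trajectory leaves it. It follows that the set of points flowing to $z_0$, including $z_0$ itself, is open. These sets partition the connected manifold $Z$. So $r_P$ has exactly one zero, which we call $\kappa(P)$, and
$$
d(z,\kappa(P))\le r_P(z)\quad\text{for all }z\in Z.
$$
By uniqueness $\kappa$ is equivariant. Since $\Phi(z)\perp P_z$, we have $\kappa(P_z)=z$.

Now take $P,P'\in\cS$. By the Cartan decomposition, $P'$ has an orthonormal basis $\cosh t_j\,f_j+\sinh t_j\,e_j$. Here the $f_j$ form an orthonormal basis of $P$, the $e_j$ with $t_j>0$ are orthonormal in $P^\perp$, and $d(P,P')^2=\sum t_j^2$. A unit vector of $P^\perp$ has a $P'$-component of length at most $\sinh(\max t_j)$. Therefore
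$$
d(\kappa(P),\kappa(P'))\le r_{P'}(\kappa(P))\le d(P,P'),
$$
which completes the proof of (\ref{kappa}).

In particular $d(z,\gamma z)\le d(P_z,\rho(\gamma)P_z)$ for all $z$ and $\gamma$. An element of the kernel thus acts trivially on $Z$, so $\rho$ is faithful. By the Milnor--\v Svarc lemma the same inequality shows that $\rho$ is a quasi-isometric embedding, and in particular discrete.

Suppose finally that all eigenvalues of $\rho(\gamma)$ have modulus $1$. Then its hyperbolic part is trivial, so $\inf_Pd(P,\rho(\gamma)P)=0$. By (\ref{kappa}) we get $\inf_zd(z,\gamma z)=0$. As the action is proper and cocompact, $\gamma$ has a fixed point, and hence finite order. \qed

\subsection{Proof of Theorem \ref{main}}

Part (i) is Theorem \ref{general} applied to $\Lambda=\Gamma_p$, $Z=Z_p$ and the map $\Phi$ of Lemma \ref{monodromy} below.

For (ii) we adapt the classical argument on algebraic limits of Kleinian groups. Let $K=\ker\rho_i$ and $l=\dim_{\mathbb R}PGL(6,\bc)$. Take $g_0,\dots,g_l\in K$ and put
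$$
g=[g_0,[g_1,\dots[g_{l-1},g_l]\dots]].
$$
Since $q_p\to i$, all the $\rho_{q_p}(g_j)$ lie in the neighbourhood $U$ of Theorem \ref{zass} when $p$ is large. By (i) they belong to a discrete group. So they lie in a nilpotent group of class at most $l$, and $\rho_{q_p}(g)=1$. By (i) again, $g\in\Gamma[p]$ for all large odd $p$.

Every homomorphism from $\Gamma^0$ to a finite $3$-group kills $\Gamma[3^k]$ for large $k$. Hence $g=1$, and $K$ is a nilpotent normal subgroup of $\Gamma$. But $\Gamma$ has a subnormal series with quotients $F_3$, $F_2$ and $\mathfrak S_5$, none of which has a non-trivial nilpotent normal subgroup. Thus $K=1$.

For $q=i$ the matrices $S_j$ lie in $GL(6,\bz[i])$. Their action by conjugation on $6\times6$ matrices over $\bz[i]$ embeds $\Gamma$ in $GL(72,\bz)$. The group $B_4/Z(B_4)$ is the stabilizer of a puncture in $\Gamma$, and $B_4$ embeds in $B_4/Z(B_4)\times\bz$ by means of the exponent sum. Finally $B_4/Z(B_4)$ has index two in $\Aut(F_2)$ \cite{DFG}, and inducing a faithful integral representation gives another one. \qed

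\subsection{Proof of Theorem \ref{amu}}

Replacing $\phi$ by a power, we may assume that $\phi\in\Gamma^0$. It is enough to find one odd $p\ge7$ for which $\phi$ has infinite order in $\Gamma_p$. Indeed, write $\phi$ as a word in the $\sigma_j$. For $|q|=1$ the corresponding product of the $S_j$ has determinant of modulus $1$. By Theorem \ref{general} it has an eigenvalue off the unit circle at $q=q_p$, and hence for $q$ in an open arc of the circle. Every root of unity of large order has a Galois conjugate in this arc, and the theorem follows. This last step is taken from \cite{AMU}.

Suppose then that $\phi$ has finite order in every $\Gamma_p$. We let $p\to\infty$ and write $C$ for constants independent of $p$. By Theorem \ref{main} and the convergence $\rho_{q_p}\to\rho_i$,
\begin{equation}\label{escape}
\text{each $g\ne1$ in $\Gamma$ lies in $\Gamma[p]$ for only finitely many odd $p$.}
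\end{equation}

Fix a base point of $\cT$, with images $z\in Z_p$ and $m_0\in M_{0,5}$. By Lemma \ref{monodromy} and the Schwarz lemma for period maps, $d(P_z,\phi P_z)\le C$. Having finite order in $\Gamma_p$, the element $\phi$ fixes a point of $\cS$. Join $P_z$ to that point by a geodesic $P(s)$, $0\le s\le1$. By convexity $d(P(s),\phi P(s))\le C$.

Apply $\kappa$ to the segments $[P(s),\phi P(s)]$ and project to $Y$. We obtain a continuous family of loops $\ell_s$ in $Y$, each the image of a path of length at most $C$ in $Z_p$. The loop $\ell_0$ is based at $m_0$. The loop $\ell_1$ is constant, at the image of a fixed point of $\phi$. For large $p$ this image lies on $D$, by (\ref{escape}) and because $\Gamma^0/\Gamma[p]$ acts freely on $\cT/\Gamma[p]$.

Let $\lambda:Y\to\bp^1$ be the cross-ratio of four of the punctures. Its fibres over $0,1,\infty$ are unions of curves $D_{jk}$. So it lifts to a holomorphic map from $Z_p$ to the disc which uniformizes the $(p,p,p)$ triangle orbifold. By Lemma \ref{monodromy} and Yau's Schwarz lemma, $\lambda\circ\ell_s$ has length at most $C$ in the hyperbolic metric of this orbifold. As $p\to\infty$ these metrics converge, locally uniformly on $\bc\setminus\{0,1\}$, to the complete hyperbolic metric. The cross-ratios embed $M_{0,5}$ properly in a power of $\bc\setminus\{0,1\}$, and each $D_{jk}$ is the common zero set of two of them. We deduce two facts.
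\begin{enumerate}[label=(\alph*)]
\item For each compact $Q\subset M_{0,5}$ and all large $p$, the loops $\ell_s$ based in $Q$ stay in a fixed compact subset of $M_{0,5}$. Their lengths in a fixed Riemannian metric are bounded independently of $p$.
\item A tubular neighbourhood $U_{jk}$ of $D_{jk}$ contains an open neighbourhood $U_{jk}'$ such that, for all large $p$, the loops $\ell_s$ based in $U'_{jk}$ stay in $U_{jk}$.
\end{enumerate}

Choose $Q$ so that its interior contains $m_0$ and the complement of $\bigcup U'_{jk}$. By (a), $\ell_0$ represents an element $\psi$ of a fixed finite subset of $\Gamma^0$. Its lift joins $z$ to $\phi z$, so $\psi^{-1}\phi\in\Gamma[p]$. By (\ref{escape}), $\psi=\phi$ for large $p$.

Let $s$ be the first time at which the base point of $\ell_s$ reaches $\partial Q$. By (a), $\ell_0$ and $\ell_s$ are freely homotopic in $M_{0,5}$. By (b), $\ell_s$ lies in some $U_{jk}\setminus D$. The mapping class of such a loop preserves the curve which is pinched along $D_{jk}$. So $\phi$ is reducible, a contradiction. \qed

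\section{A modified symmetric square on the Hirzebruch surfaces}

It remains to construct the map $\Phi$. We define a Higgs bundle of rank six on $X$, check the hypotheses of Theorem \ref{simpson}, and identify its monodromy. Let $T$ be the tangent bundle of $X$ and put
$$
c=\frac{p-5}2 .
$$

\subsection{The bundle and its Chern classes}

Let $N$ be the sheaf of meromorphic sections of $S^2T$ which equals $S^2T$ off $R$, and which in adapted coordinates has the basis
\begin{align*}
&t^{-c}\partial_t^2,\quad\partial_t\partial_s,\quad\partial_s^2&&\text{near a smooth point of }R,\\
&t^{-c}\partial_t^2,\quad\partial_t\partial_s,\quad s^{-c}\partial_s^2&&\text{near a node.}
\end{align*}
A change of adapted coordinates multiplies $t$ by a unit. It replaces $\partial_t$ by a unit multiple of itself plus a multiple of $t^{p-1}\partial_s$. Since $c\le p-1$, the sheaf $N$ is a well defined vector bundle containing $S^2T$. Set
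$$
\cE=\cO\oplus T\oplus N,\qquad L=\cO\Big(\frac{p-1}2H\Big),\qquad E=L\otimes\cE=E^0\oplus E^1\oplus E^2 .
$$
A tangent vector $w$ acts on $\cE$ by multiplication:
$$
\theta_w(1)=w,\qquad\theta_w(w')=ww'\in N,\qquad\theta_w(N)=0 .
$$
These operators commute, so $\theta\wedge\theta=0$. For $p=5$ we would have $c=0$, and $E$ would be the Higgs bundle of $S^2(V)$ on a ball quotient.

Filter $N/S^2T$ by the order of the pole. The graded piece generated by $t^{-m}\partial_t^2$ along $R_{jk}$ is $\cO_{R_{jk}}((m+2)R_{jk})$, for $1\le m\le c$. Hence
$$
\ch(N)=\ch(S^2T)+\sum_{j<k}\big(e^{(c+2)R_{jk}}-e^{2R_{jk}}\big).
$$
By (\ref{numbers}),
$$
c_1(\cE)=-4K_X+cR\equiv-3(p-1)H=-6c_1(L),
$$
so $c_1(E)\equiv0$. Next,
$$
\ch_2(T)=\tfrac12K_X^2-c_2(X)=\tfrac12p^3(p^2-10),\qquad\ch_2(S^2T)=4\,\ch_2(T)+\tfrac12K_X^2 .
$$
Since $c+2=(p-1)/2$, this gives
$$
\frac{\ch_2(\cE)}{p^3}=\frac52(p^2-10)+\frac52(p-2)^2-5\Big(\frac{(p-1)^2}4-4\Big)=\frac{15}4(p-1)^2 .
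$$
Thus $\ch_2(\cE)=3c_1(L)^2$, and
$$
\ch_2(E)=\ch_2(\cE)+c_1(\cE)c_1(L)+3c_1(L)^2=0 .
$$
We have proved the following.

\begin{lemma}\label{chern}
The classes $c_1(E)$ and $\ch_2(E)$ vanish in rational cohomology.
\end{lemma}

\subsection{Restriction to the branch curves and stability}

Let $C$ be a component of $R_{jk}$, and let $pd$ be the degree of $C\to D_{jk}$. Let $\nu$ be the normal bundle of $C$ and $\Sigma$ the divisor of nodes of $R$ on $C$. The projection formula and the Riemann--Hurwitz formula give
$$
\deg\nu=-d,\qquad\deg\Sigma=3d,\qquad\deg T_C=(3-p)d,\qquad H\cdot C=d .
$$
The group $\bz/p$ of deck transformations fixing $C$ pointwise acts on $\cE|_C$ with the distinct weights $0$, $1$ and $c+2$. Its eigenbundles are preserved by $\theta_w$ for $w$ tangent to $C$. So the Higgs bundle $E|_C$ is the direct sum of three Higgs bundles. We list them with the degrees of their line summands, in units of $d/2$:
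$$
\begin{array}{ll}
L\otimes\big(\cO\oplus T_C\oplus T_C^2(c\Sigma)\big),\qquad&(p-1,\ 5-p,\ -4),\\[3pt]
L\otimes\big(\nu\oplus\nu\,T_C\big),&(p-3,\ 3-p),\\[3pt]
L\otimes\nu^{c+2},&(0).
\end{array}
$$
Each has degree zero. In each, $\theta$ maps every line but the last non-trivially to the next. The proper invariant subbundles are therefore the final segments, and these have negative degree. So $E|_C$ is a sum of three stable Higgs bundles of degree zero and of different ranks. It follows that an invariant subsheaf of $E|_C$ has degree at most zero, with equality only if it is a sum of some of the three.

Let $F\subset E$ be a saturated $\theta$-invariant subsheaf. As $X$ is a smooth surface, $F$ is locally free, and it is a subbundle outside a finite set. So $F|_C$ injects into $E|_C$, and $c_1(F)\cdot C\le0$ for every component $C$ of $R$.

Suppose that $c_1(F)\cdot H\ge0$. Since $R\equiv2H$, equality holds for every $C$, and each $F|_C$ is a sum of some of the three summands. Look at a node, and trivialize $L$ there. The summands for $t=0$ and for $s=0$ give two partitions of the basis of the fibre:
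\begin{align*}
&\{1,\ \partial_s,\ s^{-c}\partial_s^2\},&&\{\partial_t,\ \partial_t\partial_s\},&&\{t^{-c}\partial_t^2\};\\
&\{1,\ \partial_t,\ t^{-c}\partial_t^2\},&&\{\partial_s,\ \partial_t\partial_s\},&&\{s^{-c}\partial_s^2\}.
\end{align*}
A set which is a union of blocks of both partitions is empty or is the whole basis. So $F=0$ or $F=E$. This proves the second lemma.

\begin{lemma}\label{stable}
The Higgs bundle $(E,\theta)$ is stable with respect to $H$.
\end{lemma}

\subsection{The period map and its monodromy}

By Lemmas \ref{chern} and \ref{stable}, Theorem \ref{simpson} applies. The space $W$ of flat sections of $E$ over $Z_p$ carries a form $h$ of signature $(4,2)$, which is positive on $E^0\oplus E^2$ and negative on $E^1$. Put
$$
\Phi(z)=E^0_z\subset W .
$$
Modulo $E^0$, the flat connection acts on sections of $E^0$ as $\theta$. So $\Phi$ is holomorphic and $d\Phi$ is the isomorphism $\theta:T\to\Hom(E^0,E^1)$. Thus (\ref{positivity}) holds, and $P_z=E^1_z$.

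Flatness shows that the curvature form $\omega=iF(E^0)$ is a fixed multiple of the fundamental form of the induced metric, which is therefore K\"ahler. It also gives $i\,\mathrm{tr}\,F(E^1)=-\omega+\beta$, where $\beta\ge0$ comes from $\theta:E^1\to E^2\otimes\Omega^1$. Since $T=\Hom(E^0,E^1)$, the Ricci form is $-3\omega+\beta\ge-3\omega$.

The group $\Gamma_p$ acts on $X$ through a finite quotient and preserves adapted coordinates. So it acts on $(\cE,\theta)$. For $g\in\Gamma_p$ we have $g^*E=E\otimes\chi$, where $\chi=g^*L\otimes L^{-1}$ is numerically trivial and hence has a flat unitary metric. By the uniqueness in Theorem \ref{simpson}, $g$ preserves the flat structure of $\bp(E)=\bp(\cE)$, and it preserves $h$ up to a positive factor. We obtain a homomorphism
$$
\rho:\Gamma_p\to PU(W)
$$
for which $\Phi$ is equivariant. If $g$ fixes $z\in Z_p$, then $\rho(g)$ is the projectivized action of $g$ on $\cE_z$.

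Put $\eta=\xi^{c+2}$. For $q=q_p$ we have $\xi=-q^2$ and $\eta=-q^{-1}$. Consider the following two properties of a homomorphism $\Gamma\to PGL(6,\bc)$.
\begin{enumerate}[label=(\Alph*)]
\item The images of $\sigma_1$ and $\sigma_3$ have commuting lifts with the joint eigenvalues
$$
(\eta,1),\quad(1,\eta),\quad(1,1),\quad(1,\xi),\quad(\xi,1),\quad(\xi,\xi).
$$
\item A lift of the image of $\iota$ has non-zero trace.
\end{enumerate}

The representation $\rho$ has both properties. Indeed, by (\ref{local}) the vectors
$$
t^{-c}\partial_t^2,\quad s^{-c}\partial_s^2,\quad1,\quad\partial_s,\quad\partial_t,\quad\partial_t\partial_s
$$
of $\cE_o$ have these joint eigenvalues, and $\iota$ permutes them with trace $2$.

So does $\rho_{q_p}$. The matrices $S_1$ and $S_3$ are triangular in the ordered basis $x_1,x_3,y,x_4,x_5,x_2$, with the diagonal entries listed in (A). Let $J$ be the map $x_j\mapsto x_{4-j}$, $y\mapsto y$, which has trace $2$, and let $J'$ be a lift of $\rho_{q_p}(\iota)$. Both conjugate $S_j$ to $S_{4-j}$. No scalar factor can occur here, because the three eigenvalues of $S_j$ have different multiplicities. So $JJ'$ commutes with every $S_j$, and it preserves the simple eigenline $\bc x_1$ of $S_1$. As $x_1$ generates $\bc^6$ under the $S_j$, the matrix $JJ'$ is scalar. This gives (B).

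We now show that (A) and (B) determine the homomorphism up to conjugacy. The $\sigma_j$ are conjugate, so the image of each has a unique lift $A_j$ with eigenvalues $1,\xi,\eta$ of multiplicities $3,2,1$. By uniqueness these lifts satisfy the braid relations exactly. Thus $A_3$ and $A_4$ define a representation of $B_3$ on each eigenspace $W_a$ of $A_1$, for $a\in\{1,\xi,\eta\}$.

On the line $W_\eta$ we have $A_3=A_4=1$. So (\ref{twist}) lifts to
$$
(A_3A_4)^3=\eta^{-2}A_1^2=-\xi A_1^2 .
$$
If $W_1$ or $W_\xi$ were reducible, it would have a one-dimensional subquotient. On it $A_3$ and $A_4$ would act by the same scalar $b$, with $b^6=-\xi a^2$. For $a=1$ and $b=1,\xi,\eta$ this reads $\xi=-1$, $\xi^5=-1$, $\xi^4=1$, respectively. For $a=\xi$ and $b=1,\xi$ it reads $\xi^3=-1$. All of these are false for $p\ge7$, so each $W_a$ is irreducible.

An irreducible representation of $B_3$ of dimension at most three is determined by the eigenvalues of a standard generator \cite{TW}. Hence the triple $A_1,A_3,A_4$ is unique up to conjugacy. Fix it, together with joint eigenvectors $e_{a,b}$ of $A_1$ and $A_3$.

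Lift the image of $\iota$ to an involution $I$. Since $IA_1I=A_3$, it sends $e_{a,b}$ to a multiple of $e_{b,a}$. By (B) it has the same sign on $e_{1,1}$ and $e_{\xi,\xi}$, and we may take this sign to be $+$. Conjugation by a matrix which is scalar on each $W_a$ does not change $A_1,A_3,A_4$. By such a conjugation we arrange that $Ie_{1,\xi}=e_{\xi,1}$ and $Ie_{1,\eta}=e_{\eta,1}$. Now $I$ is determined. Since $\sigma_1,\sigma_3,\sigma_4,\iota$ generate $\Gamma$, the homomorphism is determined too.

So $\rho$ is conjugate to $\rho_{q_p}$, and we arrive at the lemma used in \S3.

\begin{lemma}\label{monodromy}
For odd $p\ge7$, the representation $\rho_{q_p}$ factors through $\Gamma_p$ and projectively preserves a Hermitian form of signature $(4,2)$. There is an equivariant holomorphic map $\Phi:Z_p\to\bp^5$, with values in the positive lines, which satisfies (\ref{positivity}). The flag $\Phi(z)\subset\Phi(z)\oplus P_z$ is a period map with Hodge numbers $(1,2,3)$. The induced metric on $Z_p$ is K\"ahler, and its Ricci curvature is bounded below independently of $p$.
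\end{lemma}

\begin{rem}
The construction needs $c=(p-5)/2$ to be an integer, and it says nothing about $\Gamma_p$ for even $p$. Theorem \ref{general} needs the number of negative squares of $h$ to equal the dimension of $Z$, and we know no suitable sequence of representations for six or more punctures. So the linearity of $B_n$ over $\bz$ for $n\ge5$ is not settled here. It is natural to ask whether the representation with all colours $2$ at $q=i$ is faithful for every number of punctures greater than five.
\end{rem}

\end{document}
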